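\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\dS}{d_{\FS}}
\newcommand{\dF}{d_{\FF}}

\title{Convex cocompact subsets of $\Out(F_n)$ are strongly contracting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\Out(F_n)$, $n\geq 3$, has an explicit finite generating set for which all fully irreducible elements, and all convex cocompact subgroups, are strongly contracting. It follows that they are weakly contracting in every Cayley graph and that $\Out(F_n)$ has exactly quadratic divergence. These results come from a four-point inequality relating the spine of Outer space to the free factor graph. The same inequality gives a linear bound on the word length of conjugators between fully irreducible elements whose translation length on the free factor graph is bounded below.
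\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Contracting directions}
A subset of a metric space is \emph{strongly contracting} if the balls that miss it have uniformly bounded closest-point projections to it. Much of the counting theory of hyperbolic groups extends to groups containing an element whose orbits have this property \cite{ACT,Ya,GY}. However, the property depends on the metric: it fails for a pseudo-Anosov element in a certain Cayley graph of a mapping class group \cite{RV}. One therefore looks for a \emph{geometric model} of the group, meaning a proper cobounded action on a geodesic space, in which the expected elements are strongly contracting. Sisto and Zalloum \cite{SZ} found such a model for mapping class groups by proving that Morse subsets of injective spaces are strongly contracting. Further results of this kind, under another nonpositive curvature hypothesis, appear in \cite{DSZ}.

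This approach is not available for $\Out(F_n)$, $n\geq3$. Its Dehn function is exponential \cite{BV}, so none of its geometric models is injective or even has a bounded quasi-geodesic combing. Algom-Kfir \cite{AK} proved that axes of fully irreducible elements are strongly contracting in Outer space with the Lipschitz metric, and this was extended in \cite{BF,DT}. That action is not cobounded and it distorts word length exponentially. In the group itself one obtains the Morse property \cite{AK,ADT}, and hence superlinear divergence. To our knowledge it has remained open whether fully irreducible elements are even weakly contracting for a word metric, and what the divergence of $\Out(F_n)$ is; see \cite[Section 6]{BD}.

\subsection*{The spine of Outer space}
Let $K$ be the $1$-skeleton of the spine of Outer space \cite{CV}. Its vertices are the marked graphs of rank $n$, separating edges being allowed, and two vertices are adjacent when one is obtained from the other by collapsing a forest. We write $d$ for the path metric of $K$, and $\dF$ for the distance between projections to the free factor graph $\FF$.

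Following \cite{HaHe}, a finitely generated subgroup of $\Out(F_n)$ is \emph{convex cocompact} if its orbit maps to $\FF$ are quasi-isometric embeddings. Every fully irreducible element generates such a subgroup \cite{BF}. Definition \ref{def:cc} gives the corresponding notion for subsets of $K$. Our main result is that the spine is a geometric model of the required kind.

\begin{introthm}\label{thm:main}
For $n\geq 3$, every convex cocompact subset of $K$ is strongly contracting, quantitatively. In particular, this holds for the orbits of all fully irreducible elements and all convex cocompact subgroups of $\Out(F_n)$.
\end{introthm}

\subsection*{A four-point inequality}
We deduce Theorem \ref{thm:main} from a statement about arbitrary points of $K$.

\begin{introthm}\label{thm:four}
For each $n\geq3$ there exists $R$ such that, for all vertices $x,x',y,y'$ of $K$,
\[
\dF(x,x')+\dF(y,y')\geq \dF(x,y)+\dF(x',y')+R
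\]
implies
\[
d(x,y')\leq d(x,x')+2\,d(y,y')+R.
\]
\end{introthm}

The hypothesis says that, in $\FF$, the geodesics from $x$ to $x'$ and from $y$ to $y'$ run together for a definite distance. The conclusion says that the two pairs are then close in $K$, compared with their own diameters. Strong contraction depends on the coefficient of $d(x,x')$ being exactly $1$.

We do not obtain the full analogue of \cite{SZ}, since Theorem \ref{thm:main} says nothing about Morse subsets that are not convex cocompact. Hamenst\"adt has announced that there are stable subgroups of this kind, see \cite{ADT}.

\begin{question}
Does $\Out(F_n)$ have a geometric model in which every Morse geodesic is strongly contracting?
\end{question}

\subsection*{Consequences for $\Out(F_n)$}
Fix a marked rose $o\in K$. Let $S$ be the set of nontrivial $g\in\Out(F_n)$ such that $o$ and $go$ are obtained from one marked graph by collapsing maximal trees. This is a finite generating set, and it contains the Whitehead automorphisms.

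\begin{introthm}\label{thm:cayley}
Let $n\geq3$ and let $H<\Out(F_n)$ be convex cocompact.
\begin{enumerate}
\item $H$ is strongly contracting in the Cayley graph of $\Out(F_n)$ with respect to $S$.
\item $H$ is weakly contracting for the word metric $d'$ of any finite generating set. That is, there are $\epsilon,D>0$ and a map $p\colon\Out(F_n)\to H$ with $d'(g,p(g))\leq D\,d'(g,H)$ and
\[
d'(g,g')\leq \epsilon\, d'(g,H)+1\quad\Longrightarrow\quad d'(p(g),p(g'))\leq D.
\]
\end{enumerate}
\end{introthm}

By item (1), the results of \cite{ACT,Ya,GY} on actions with a strongly contracting element apply to this Cayley graph. Some conclusions of that theory, notably growth tightness and exponential genericity, have recently been obtained for all generating sets by other means \cite{DY}.

\subsubsection*{Divergence}
Fix a Cayley graph and $\delta\in(0,1)$. Let $\operatorname{div}_\delta(r)$ be the least $L$ such that any two elements of length $r$ are joined by a path of length at most $L$ that avoids the open ball of radius $\delta r$ about the identity. For small $\delta$, the growth type of this function is a quasi-isometry invariant called the \emph{divergence}, see \cite{DMS}.

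\begin{introthm}\label{thm:div}
For $n\geq 3$, the divergence of $\Out(F_n)$ is quadratic. More precisely, for every finite generating set and every sufficiently small $\delta$, there is $C$ such that $r^2/C\leq\operatorname{div}_\delta(r)\leq Cr^2$ for all large integers $r$.
\end{introthm}

The new part is the lower bound, which is realized along the axis of every fully irreducible element. The upper bound is the usual consequence of thickness \cite{BDM,BD}.

\subsubsection*{Conjugators}
Masur and Minsky \cite{MM} proved that conjugate pseudo-Anosov elements have a conjugator of linear length. Theorem \ref{thm:four} gives an analogue for $\Out(F_n)$. Write $\tau(\phi)$ for the stable translation length of $\phi$ on $\FF$, which is positive when $\phi$ is fully irreducible.

\begin{introthm}\label{thm:conj}
Fix $n\geq3$ and a word length $|\cdot|$ on $\Out(F_n)$. There is $C$ such that any two conjugate fully irreducible elements $\phi,\psi$ are conjugate by an element $g$ with
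\[
|g|\leq C\big(1+\tau(\phi)^{-1}\big)\big(|\phi|+|\psi|\big).
\]
\end{introthm}

\subsection*{Outline}
Section \ref{sec:prelim} describes free splittings by partitions of $\partial F_n$. Section \ref{sec:surgery} studies Hatcher's sphere surgery \cite{Hat} in this language. Surgery paths can be much longer than geodesics of $K$, but we show that they never move away from their target. This replaces the convexity of balls used in \cite{SZ}.

Several ingredients of Section \ref{sec:surgery} have predecessors. Transporting a path across a collapse or a refinement is the combing technique of Handel--Mosher \cite{HM} and Hilion--Horbez \cite{HiHo}. Lemma \ref{lem:colours} and Proposition \ref{prop:efficient} are versions of results in \cite{HiHo}, proved here to avoid a translation between models. Lemma \ref{lem:commute} is in the spirit of the comparison of opposite surgery paths by Clay--Qing--Rafi \cite{CQR}. Those papers study the free splitting graph, whereas our use of these tools is to control distances in $K$.

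Theorems \ref{thm:four} and \ref{thm:main} are proved in Section \ref{sec:main}, and Theorems \ref{thm:cayley}, \ref{thm:div} and \ref{thm:conj} in Section \ref{sec:consequences}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $F=F_n$ with $n\geq 3$. Points of graphs are vertices unless we say otherwise.

\begin{definition}(Spheres and systems)
A \emph{half-space} is a nonempty proper clopen subset $E\subset\partial F$. The pair $\{E,E^c\}$ is a \emph{sphere}, with \emph{sides} $E$ and $E^c$. Two half-spaces $E,U$, or the corresponding spheres, \emph{cross} if each of $E,E^c$ meets each of $U,U^c$. Otherwise they are \emph{nested}. A \emph{system} is a nonempty $F$-invariant set of pairwise nested spheres with finitely many orbits.
\end{definition}

We often name a sphere by one of its sides, so that $E\in z$ means $\{E,E^c\}\in z$. We use the following standard facts, see \cite{Du,SS,Hat}.

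\begin{itemize}
\item Systems correspond bijectively to free splittings of $F$. These are the nontrivial minimal actions on simplicial trees with trivial edge stabilizers and no vertices of valence two. Spheres correspond to edges, and passing to a subsystem corresponds to collapsing the other edges. A system has at most $3n-3$ orbits. Vertex stabilizers are free factors, and the sum of their ranks over the orbits of vertices is at most $n$.
\item A nontrivial $g\in F$ is elliptic in the tree of $z$ if and only if no sphere of $z$ separates the two fixed points of $g$ in $\partial F$.
\item A sphere has trivial stabilizer, and it crosses only finitely many spheres of any given system. Hence, for systems $z$ and $\Sigma$, the number $i(z,\Sigma)$ of orbits of crossing pairs in $z\times\Sigma$ is finite.
\end{itemize}

The \emph{free splitting graph} $\FS$ has the systems as vertices, two being adjacent if one contains the other. The graph $K$ is the subgraph spanned by the systems with no nontrivial elliptic element. We write $\dS$ and $d$ for their respective path metrics. The graph $K$ is connected and locally finite, and $\Out(F)$ acts on it properly and cocompactly \cite{CV}. Its vertices that are minimal under inclusion are the roses, and $\Out(F)$ permutes them transitively.

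The vertices of the \emph{free factor graph} $\FF$ are the conjugacy classes of nontrivial proper free factors, and its edges are given by inclusion. For a system $z$, let $\pi(z)\subset\FF$ be the set of classes of vertex stabilizers of its one-orbit subsystems. We set
\[
\dF(z,w)=\diam\big(\pi(z)\cup\pi(w)\big).
\]
This function is $\Out(F)$-invariant and satisfies the triangle inequality.

\begin{theorem}[\cite{HM,BF,KR}]\label{thm:hyp}
The graphs $\FS$ and $\FF$ are hyperbolic. The map $\pi$ is coarsely well defined and coarsely Lipschitz. It sends each geodesic of $\FS$ to within uniformly bounded Hausdorff distance of a geodesic of $\FF$ joining the images of its endpoints.
\end{theorem}

We write $\approx$ and $\lesssim$ for equalities and inequalities that hold up to an \emph{additive} error depending only on $n$. Similarly, ``near'' means within a distance depending only on $n$, and $[a,b]$ denotes a geodesic of $\FS$. By Theorem \ref{thm:hyp},
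\begin{equation}\label{eq:between}
p\text{ is near }[a,b]\quad\Longrightarrow\quad \dF(a,b)\approx\dF(a,p)+\dF(p,b).
\end{equation}
We also fix $c_0=c_0(n)$ such that $\dF(z,w)\leq c_0$ whenever $\dS(z,w)\leq 1$, and whenever $z$ and $w$ have a common nontrivial elliptic element. The second requirement can be met because the intersection of two free factors is a free factor of both.

\begin{definition}(Strongly contracting)
For a subset $Y$ of a metric space, let $\pi_Y(x)=\{y\in Y: d(x,y)\leq d(x,Y)+1\}$. We call $Y$ \emph{$D$-strongly contracting} if $\diam\pi_Y(B)\leq D$ for every ball $B$ disjoint from $Y$.
\end{definition}

\begin{definition}(Convex cocompact)\label{def:cc}
An edge path $\gamma$ in $K$ is \emph{$C$-progressing} if
\[
\dF(\gamma(s),\gamma(t))\geq |s-t|/C-C
\]
for all integers $s,t$ in its domain. A set $Y$ of vertices of $K$ is \emph{$C$-convex cocompact} if any two of its points are joined by a $C$-progressing path in the $C$-neighborhood of $Y$.
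\end{definition}

An orbit of a convex cocompact subgroup $H$ is a convex cocompact set, since word geodesics of $H$ give the required paths.

\section{Surgery does not leave balls}\label{sec:surgery}

\subsection{Surgery}
The following is surgery along an innermost disc, written in terms of ends.

\begin{definition}(Surgery)\label{def:surgery}
Let $z$ and $\Sigma$ be systems. Suppose that $E\in z$ crosses $U\in\Sigma$, and that no half-space of $z$ properly contained in $E$ crosses $U$. Let $z'$ be obtained from $z$ by replacing the orbit of the sphere $E$ with the orbits of the spheres
\[
E_1=E\cap U\qquad\text{and}\qquad E_2=E\cap U^c.
\]
We say that $z'$ is obtained by a \emph{surgery at $E$ directed by $\Sigma$}. We write $z\rightsquigarrow_\Sigma w$ if $w$ is obtained from $z$ by a finite, possibly empty, sequence of surgeries directed by $\Sigma$.
\end{definition}

A surgery is possible whenever $i(z,\Sigma)>0$. Indeed, choose $U\in\Sigma$ crossing a sphere of $z$, and take $E$ minimal among the finitely many half-spaces of $z$ that cross $U$. In the situation of the definition,
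\begin{equation}\label{eq:pure}
H\in z\text{ and }H\subsetneq E\quad\Longrightarrow\quad H\subset E_1\text{ or }H\subset E_2.
\end{equation}
This is because $H$ does not cross $U$, while $H^c\supset E^c$ meets both $U$ and $U^c$.

\begin{lemma}\label{lem:basic}
In Definition \ref{def:surgery}, the following hold.
\begin{enumerate}
\item $z\cup z'$ is a system. In particular, $z'$ is a system and $\dS(z,z')\leq2$.
\item $i(z',\Sigma)<i(z,\Sigma)$.
\item Every element that is elliptic in $z'$ is elliptic in $z$. In particular, $z\in K$ implies $z'\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every sphere of $z$ has a side that is either properly contained in $E$ or contained in $E^c$. By \eqref{eq:pure}, it is nested with $E_1$ and $E_2$. It remains to compare $E_i$ with $gE_j$ for $g\neq1$. They are disjoint if $E\cap gE=\emptyset$, and they are nested by \eqref{eq:pure} if one of $E,gE$ contains the other.

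In the remaining case $gE^c\subsetneq E$ and $E^c\subsetneq gE$. By \eqref{eq:pure}, there are a side $V$ of $U$ and a side $V'$ of $gU$ with $gE^c\subset V$ and $E^c\subset V'$. Since $E$ crosses $U$, the set $V'$ meets both sides of $U$, and $V$ meets both sides of $gU$. As $U$ and $gU$ are nested, we must have $V^c\subset V'$. We also have $V^c\subset gE$. Therefore
\[
E\cap V^c\ \subset\ (E\cap V)^c=E^c\cup V^c\ \subset\ gE\cap V'\ \subset\ \big(gE\cap (V')^c\big)^c,
\]
which shows that all four pairs $E_i,gE_j$ are nested.

(2) Each sphere of $\Sigma$ has a side $V$ contained in $U$ or in $U^c$, say in $U$. Then $V$ is disjoint from $E_2$. Suppose that $V$ crosses $E_1$. Then $V$ meets $E$ and $E^c$, and so does $V^c\supset U^c$, so $V$ crosses $E$. Thus a sphere of $\Sigma$ crosses at most one of $E_1,E_2$, and does so only if it crosses $E$. The sphere $U$ crosses $E$ but neither $E_1$ nor $E_2$.

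(3) If $E$ separates two points of $\partial F$, then so does one of $E_1,E_2$.
\end{proof}

\begin{lemma}(Transport)\label{lem:transport}
Let $z=z_0,\dots,z_m=z'$ be a sequence of surgeries directed by $\Sigma$, and let $w$ be a system.
\begin{enumerate}
\item If $w\subset z$, then $w\rightsquigarrow_\Sigma w'$ for some $w'\subset z'$.
\item If $w\supset z$, then $w\rightsquigarrow_\Sigma w'$ for some $w'\supset z'$, through systems each of which contains some $z_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction it suffices to treat one surgery, with $E$ and $U$ as in Definition \ref{def:surgery}.

(1) If $E\in w$, perform the same surgery on $w$. Otherwise take $w'=w$.

(2) Suppose that some half-space of $w$ properly contained in $E$ crosses $U$, and choose a minimal one. It does not belong to $z$, so surgery at it produces a system that still contains $z$. By Lemma \ref{lem:basic}(2), after finitely many such surgeries no such half-space remains. We can then perform the surgery at $E$.
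\end{proof}

Applying the lemma repeatedly, we can transport surgeries along a path. Precisely, let $w_0,\dots,w_k$ be a path in $\FS$ and let $w_0\rightsquigarrow_\Sigma w_0'$. Then there are systems $w_j'$ with $w_j\rightsquigarrow_\Sigma w_j'$ and $\dS(w'_j,w'_{j+1})\leq1$ for all $j$. This gives an inequality with no error term.

\begin{corollary}\label{cor:ball}
If $x,y\in K$ and $y\rightsquigarrow_x y'$, then $d(x,y')\leq d(x,y)$.
\end{corollary}

\begin{proof}
Transport the surgeries along a geodesic of $K$ from $y$ to $x$. The new path starts at $y'$, and it lies in $K$ by Lemma \ref{lem:basic}(3). It ends at $x$, because $x$ admits no surgery directed by itself.
\end{proof}

\subsection{Surgery from both ends}
The next lemma allows us to change the system that directs a sequence of surgeries.

\begin{lemma}(Opposite surgeries commute)\label{lem:commute}
Let $a_0,\dots,a_k$ be a sequence of surgeries directed by $b_0$, and let $b_0,\dots,b_l$ be a sequence of surgeries directed by $a_0$. If no $a_i$ has a sphere in common with any $b_j$, then $b_0\rightsquigarrow_{a_k}b_l$.
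\end{lemma}

\begin{proof}
First let $k=l=1$. Say that $b_1$ is obtained by cutting $E\in b_0$ along $U\in a_0$, and that $a_1$ is obtained by cutting $W\in a_0$ along $H\in b_0$. We show that the surgery from $b_0$ to $b_1$ is directed by $a_1$. This is clear if $U\in a_1$.

Otherwise, after translating $W$ and $H$, and replacing $U$ by $U^c$ if necessary, we have $W=U$. Since $H$ crosses $U$, neither side of $H$ is properly contained in $E$. As $H$ and $E$ are nested, we may replace $H$ by $H^c$ if necessary so that $E\subset H$. Put $U'=U\cap H$, which is a half-space of $a_1$. Then
\[
E\cap U'=E\cap U=E_1.
\]
The complement of $U'$ contains $U^c$, so it meets $E$ and $E^c$. If $U'$ missed $E^c$, then $U'=E_1$ would be a sphere of both $a_1$ and $b_1$. Hence $U'$ crosses $E$. By \eqref{eq:pure}, no half-space of $b_0$ properly contained in $E$ crosses $U'$. So cutting $E$ along $U'$ is a surgery directed by $a_1$, and it produces $b_1$. Symmetrically, the surgery from $a_0$ to $a_1$ is directed by $b_1$.

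In general, we claim that each step $b_j\to b_{j+1}$ is directed by each $a_i$, and that each step $a_i\to a_{i+1}$ is directed by each $b_j$. We argue by induction on $i+j$. The first assertion holds by hypothesis when $i=0$. When $i>0$, it follows from the case just treated, applied to the steps $a_{i-1}\to a_i$ and $b_j\to b_{j+1}$. The second assertion is symmetric.
\end{proof}

\subsection{Surgery sequences that follow geodesics}
Let $z_0,\dots,z_m$ be a sequence of surgeries, and write $z_0=r_0\cup b_0$ as a union of two systems, which we call red and blue. The proof of Lemma \ref{lem:transport}(1) gives systems $r_t,b_t$ with $z_t=r_t\cup b_t$: the two pieces of a sphere inherit its colour.

\begin{lemma}\label{lem:colours}
If $r_t\cap b_t=\emptyset$ for all $t\leq m$, then the diameter of $\{z_0,\dots,z_m\}$ in $\FS$ is bounded in terms of $n$.
\end{lemma}

\begin{proof}
Say that a sphere \emph{lies in} a half-space $H$ if one of its sides is contained in $H$. A sphere \emph{separates} two others if they lie in opposite sides of it. We use two observations about half-spaces $E=E_1\sqcup E_2$.

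\begin{enumerate}
\item[(a)] If the spheres $E_1,E_2$ lie in $H$, then so does the sphere $E$. Indeed, either $E_1,E_2\subset H$, or $E^c\subset E_i^c\subset H$ for some $i$.
\item[(b)] A sphere that is nested with $E,E_1,E_2$, and distinct from them, lies in $E^c$, $E_1$ or $E_2$. Otherwise it has a side $W\subsetneq E$ meeting both $E_i$. Nestedness then forces $W$ to contain both $E_i$, which is impossible.
\end{enumerate}

When the tree of $z_t$ is collapsed to the tree of $r_t$, each blue edge is sent to a vertex. Let $V_t$ be the $F$-set of these vertices. Two blue spheres give the same vertex exactly when no red sphere separates them.

There is a natural equivariant surjection $V_{t+1}\to V_t$. If the surgery is at a blue sphere $E$, then by (b) no red sphere separates two of $E,E_1,E_2$, so $V_{t+1}=V_t$. If it is at a red sphere $E$, then the blue spheres do not change. By (b), two of them that are separated by $E$ are separated by $E_1$ or $E_2$, and this gives the surjection.

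The number of orbits of $V_t$ is nondecreasing and at most $3n-3$. While it is constant, the sum over these orbits of the ranks of the stabilizers is nonincreasing. This sum drops whenever $V_{t+1}\to V_t$ is not a bijection, because the stabilizers are free factors. Hence all but at most $(3n-3)(n+1)$ of the maps $V_{t+1}\to V_t$ are bijections.

It now suffices to bound $\dS(z_s,z_t)$ when $s\leq t$ and $V_t\to V_s$ is a bijection. In this case, the spheres of $b_t$ into which a given sphere $W\in b_s$ has been cut all give the same element of $V_t$. So they all lie in the same side of any given sphere of $r_t$. By repeated use of (a), $W$ lies in that side too. Thus $b_s\cup r_t$ is a system, and the path $z_s\supset b_s\subset b_s\cup r_t\supset r_t\subset z_t$ has length at most $4$.
\end{proof}

\begin{proposition}\label{prop:efficient}
For any systems $x,y$ there is a sequence of surgeries $y=y_0,\dots,y_m$ directed by $x$ such that:
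\begin{enumerate}
\item $\dS(y_m,x)\leq 2$;
\item every point of $[y,x]$ is near some $y_j$ in $\FS$;
\item if $i\leq j\leq k$, then $y_j$ is near $[y_i,y_k]$.
\end{enumerate}
\end{proposition}

We call such a sequence an \emph{efficient sequence from $y$ to $x$}.

\begin{proof}
For a system $w$, let $\rho(w)$ be the least $k$ for which there are one-orbit systems $s_0,\dots,s_k$ such that $s_0\subset w$, $s_k\subset x$, and each $s_i\cup s_{i+1}$ is a system. The function $\rho$ is $1$-Lipschitz on $\FS$. Call $w$ \emph{terminal} if it has a sphere that crosses no sphere of $x$. Such a sphere survives all surgeries directed by $x$. So any maximal sequence of surgeries starting at a terminal system has diameter at most $2$, and it ends within distance $2$ of $x$.

We claim that if $w$ is not terminal, then there is a sequence of surgeries $w\rightsquigarrow_x w'$, of diameter bounded in terms of $n$, such that $w'$ is terminal or $\rho(w')<\rho(w)$.

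Take $s_0,\dots,s_k$ with $k=\rho(w)\geq1$, so that $s_0\neq s_1$. Colour $s_0$ red and $s_1$ blue, and perform surgeries directed by $x$ on $z_0=s_0\cup s_1$. Stop at the first $t$ for which $i(z_t,x)=0$ or $r_t\cap b_t\neq\emptyset$. By Lemma \ref{lem:transport}(2), there is a sequence $w\rightsquigarrow_x w'\supset r_t$ each of whose terms contains one of $r_0,\dots,r_t$. Its diameter is bounded by Lemma \ref{lem:colours}, applied to all but the last step.

If $i(z_t,x)=0$, then $w'$ is terminal. Otherwise, transport $s_1\rightsquigarrow_x b_t$ along the path $s_1\subset s_1\cup s_2\supset s_2\subset\dots\supset s_k$. We obtain systems $s_1'=b_t,s_2',\dots,s_k'$, any two consecutive ones lying in a common system. Moreover $s_k'=s_k$, since $s_k\subset x$. Choose one orbit from each $s_i'$, taking the first in $r_t\cap b_t\subset w'$. This shows that $\rho(w')\leq k-1$ and proves the claim.

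Starting from $y$, apply the claim until a terminal system is reached, and then finish with any maximal sequence. The result is a concatenation of blocks of bounded diameter. Apart from the last two blocks, each decreases the Lipschitz function $\rho$. Hence the initial terms of the blocks form a quasi-geodesic with constants depending only on $n$. Items (2) and (3) follow from the hyperbolicity of $\FS$.
\end{proof}

\section{Convex cocompact subsets are strongly contracting}\label{sec:main}

\subsection{The four-point inequality}
Two points of $K$ that are close in $\FS$ may be arbitrarily far apart in $K$. The next lemma shows that surgery brings them close in $K$ as soon as it makes definite progress in $\FF$.

\begin{lemma}(Merging)\label{lem:merge}
Let $u,v\in K$ with $\dS(u,v)\leq k$. Suppose that $u\rightsquigarrow_\Sigma u'$ and $\dF(u,u')>c_0(2k+1)$. Then $v\rightsquigarrow_\Sigma v'$ for some $v'$ with $d(u',v')\leq k$.
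\end{lemma}

\begin{proof}
We may assume $\dS(u,v)=k$. Transport the surgeries along a geodesic $u=w_0,\dots,w_k=v$ of $\FS$, obtaining $u'=w_0',\dots,w_k'=v'$. Suppose that some $w_j'$ has a nontrivial elliptic element. By Lemma \ref{lem:basic}(3), this element is also elliptic in $w_j$, so $\dF(w_j,w_j')\leq c_0$. This gives $\dF(u,u')\leq c_0(2j+1)$, a contradiction. So the path $w_0',\dots,w_k'$ lies in $K$.
\end{proof}

\begin{lemma}\label{lem:corridor}
For every $\delta$ there exists $\kappa=\kappa(\delta,n)$ with the following property. Let $a,u,v\in K$, and let $q\in\FS$ lie within $\delta$ of both $[a,u]$ and $[a,v]$. If $\dF(a,q)\geq\kappa$, then every efficient sequence from $u$ to $a$ has a term $m$ with
\[
\dF(m,q)\leq\kappa\qquad\text{and}\qquad d(a,m)\leq d(a,v)+\kappa.
\]
\end{lemma}

\begin{proof}
Choose also an efficient sequence from $v$ to $a$. There is $k=k(\delta,n)$ such that the two sequences have terms $u_1$ and $v_1$, respectively, within $k/2$ of $q$ in $\FS$. Consecutive terms of the first sequence are at $\dF$-distance at most $2c_0$, and its last term is at $\dF$-distance at most $2c_0$ from $a$. So, if $\kappa$ is large, there is a first term $m$ after $u_1$ with $\dF(u_1,m)>c_0(2k+1)$, and it satisfies $\dF(m,q)\leq\kappa$.

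By Lemma \ref{lem:merge}, we have $v\rightsquigarrow_a v_1\rightsquigarrow_a v'$ for some $v'$ with $d(m,v')\leq k$. Corollary \ref{cor:ball} gives $d(a,m)\leq d(a,v')+k\leq d(a,v)+k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Approximate the four points by a tree in the hyperbolic graph $\FS$. This gives a partition of them into two pairs, and points $p,q\in\FS$, with the following properties. The geodesic joining the first pair passes near $p$, and the geodesic joining the second pair passes near $q$. Every geodesic from a point of the first pair to a point of the second passes near $p$ and then near $q$.

For each of the three partitions into pairs, consider the sum of the two $\dF$-distances. By \eqref{eq:between}, the sums for the other two partitions both exceed the sum for the chosen one by $2\dF(p,q)$, up to bounded error. If $R$ is large, the hypothesis therefore forces the pairs to be $\{x,y\}$ and $\{x',y'\}$, say in this order, and it gives $2\dF(p,q)\gtrsim R$. In particular $\dF(x,q)$ and $\dF(y',p)$ are large.

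Apply Lemma \ref{lem:corridor} to the geodesics $[x,y']$ and $[x,x']$, which both pass near $q$. We get an initial part $y'=b_0,\dots,b_l$ of an efficient sequence from $y'$ to $x$, with
\begin{equation}\label{eq:b}
\dF(b_l,q)\approx0\qquad\text{and}\qquad d(x,b_l)\lesssim d(x,x').
\end{equation}
Apply it also to $[y',x]$ and $[y',y]$, which both pass near $p$. We get an initial part $x=a_0,\dots,a_k$ of an efficient sequence from $x$ to $y'$, with
\begin{equation}\label{eq:a}
\dF(a_k,p)\approx0\qquad\text{and}\qquad d(y',a_k)\lesssim d(y,y').
\end{equation}

For $i\leq k$ and $j\leq l$, Proposition \ref{prop:efficient} shows that $a_i$ is near $[x,a_k]$ and that $b_l$ is near $[b_j,x]$. By \eqref{eq:between},
\[
\dF(x,a_i)\lesssim\dF(x,p),\qquad \dF(x,b_j)\gtrsim\dF(x,q)\approx\dF(x,p)+\dF(p,q).
\]
So, if $R$ is large, $a_i$ and $b_j$ have no sphere in common. Lemma \ref{lem:commute} now gives $y'\rightsquigarrow_{a_k}b_l$, and Corollary \ref{cor:ball} gives $d(a_k,b_l)\leq d(a_k,y')$. Combining this with \eqref{eq:b} and \eqref{eq:a}, we obtain
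\[
d(x,y')\leq d(x,b_l)+d(b_l,a_k)+d(a_k,y')\lesssim d(x,x')+2\,d(y,y').
\]
The additive error depends only on $n$, so we may take $R$ larger than it.
\end{proof}

\subsection{Strong contraction}
Let $\gamma$ be a $C$-progressing path. For $x\in K$, choose an integer $h(x)$ in the domain of $\gamma$ that minimizes $\dF(x,\gamma(h(x)))$. The projection of $\gamma$ to the hyperbolic graph $\FF$ is a quasi-geodesic. By the standard properties of closest-point projections, there is $C_1=C_1(C,n)$ such that
\begin{equation}\label{eq:lip}
|h(x)-h(x')|\leq C_1\,d(x,x'),\qquad |h(\gamma(s))-s|\leq C_1,
\end{equation}
and such that, whenever $h(x)\leq s\leq s'\leq h(x')$ and $h(x')-h(x)\geq C_1$,
\begin{equation}\label{eq:through}
\dF(x,x')\geq\dF(x,\gamma(s))+\dF(\gamma(s),\gamma(s'))+\dF(\gamma(s'),x')-C_1.
\end{equation}

\begin{lemma}\label{lem:height}
There exists $A=A(C,n)$ such that, for every integer $c\geq0$ and all $x,w\in K$,
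\[
d(x,w)\leq d(x,\gamma)+c\quad\Longrightarrow\quad |h(x)-h(w)|\leq A(c+1).
\]
\end{lemma}

\begin{proof}
Take $R$ in Theorem \ref{thm:four} to be an integer, and choose an integer $L\geq C_1$ with $2(L/C-C)-C_1\geq R$. We first show that, for every $x'\in K$,
\begin{equation}\label{eq:reach}
|h(x)-h(x')|\geq L\quad\Longrightarrow\quad d(x,\gamma)\leq d(x,x')+2L+R.
\end{equation}
Reversing $\gamma$ if necessary, assume $h(x')\geq h(x)+L$. Put $y=\gamma(h(x))$ and $y'=\gamma(h(x)+L)$. By \eqref{eq:through},
\[
\dF(x,x')+\dF(y,y')-\dF(x,y)-\dF(x',y')\geq 2\dF(y,y')-C_1\geq R.
\]
Since $d(y,y')\leq L$, Theorem \ref{thm:four} gives \eqref{eq:reach}.

Now let $N=2L+R+c+1$. If $d(x,w)\leq N$, then $|h(x)-h(w)|\leq C_1N$. Otherwise, let $x'$ be the point at distance $N$ from $w$ on a geodesic of $K$ from $x$ to $w$. Then $d(x,x')+2L+R<d(x,\gamma)$, so \eqref{eq:reach} shows that $|h(x)-h(x')|<L$. Hence $|h(x)-h(w)|\leq L+C_1N$.
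\end{proof}

The next statement contains Theorem \ref{thm:main}. The parameter $c$ accounts for points in the interiors of edges, and it will also allow us to pass to a Cayley graph.

\begin{theorem}\label{thm:main_body}
For all $C,c\geq1$ there exists $D=D(C,c,n)$ with the following property. Let $Y\subset K$ be $C$-convex cocompact. Suppose that $x,w\in K$ and $\bar x,\bar w\in Y$ satisfy
\[
d(x,w)\leq d(x,Y)+c,\qquad d(x,\bar x)\leq d(x,Y)+c,\qquad d(w,\bar w)\leq d(w,Y)+c.
\]
Then $d(\bar x,\bar w)\leq D$.
\end{theorem}

\begin{proof}
We may assume that $C$ and $c$ are integers. Join $\bar x$ to $\bar w$ by a $C$-progressing path $\gamma$ in the $C$-neighborhood of $Y$. Then $d(\cdot,Y)\leq d(\cdot,\gamma)+C$. So Lemma \ref{lem:height} applies, with constant $c+C$, to each of the pairs $(x,\bar x)$, $(x,w)$ and $(w,\bar w)$. Hence $|h(\bar x)-h(\bar w)|\leq 3A(c+C+1)$. By \eqref{eq:lip}, the length of $\gamma$ is at most $3A(c+C+1)+2C_1$.
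\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Cayley graphs}
In the notation of Section \ref{sec:prelim}, the set $S$ of the introduction is $\{g\neq1: d(o,go)\leq2\}$. It is finite and symmetric. The next lemma says that its word metric $d_S$ is a multiple of $d$, up to an additive error.

\begin{lemma}\label{lem:roses}
The set $S$ generates $\Out(F)$, and for all $g,g'\in\Out(F)$ we have
\[
d(go,g'o)\leq 2\,d_S(g,g')\leq d(go,g'o)+2.
\]
\end{lemma}

\begin{proof}
The first inequality is immediate, and so is the second when $go=g'o$. Otherwise, consider a geodesic of $K$ from $go$ to $g'o$. The inclusions along it alternate in direction, because inclusion is transitive. Since roses are minimal, the geodesic has the form
\[
go=w_0\subset w_1\supset w_2\subset\dots\supset w_{2k}=g'o.
\]
We may replace each $w_{2j}$ by a rose contained in it. As $\Out(F)$ is transitive on roses, it follows that $g^{-1}g'$ is a product of at most $k$ elements of $S$.
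\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cayley}]
Apply Theorem \ref{thm:main_body} to $Y=Ho$. By Lemma \ref{lem:roses}, its statement also holds for the subset $H$ of $(\Out(F),d_S)$, with a different constant $D$. This proves (1).

For (2), choose $\lambda$ with $d_S/\lambda\leq d'\leq\lambda d_S$, and let $p(g)$ be a $d_S$-closest point of $H$ to $g$. Then $d'(g,p(g))\leq\lambda^2d'(g,H)$. If $d'(g,g')\leq\lambda^{-2}d'(g,H)+1$, then $d_S(g,g')\leq d_S(g,H)+\lambda$. By the previous paragraph, the distance from $p(g)$ to $p(g')$ is then uniformly bounded.
\end{proof}

\subsection{Divergence}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Let $d'$ be a word metric, with word length $|\cdot|$, and let $r$ be large.

\emph{Lower bound.} Fix any $\delta\in(0,1)$ and a fully irreducible element $\phi$. Apply Theorem \ref{thm:cayley}(2) to $H=\langle\phi\rangle$, and write $p(g)=\phi^{m(g)}$. Choose $\lambda$ with $|k|/\lambda\leq|\phi^k|\leq\lambda|k|$ for all $k$. Joining consecutive powers of $\phi$ by geodesics, we find elements $a,b$ of length $r$ with $m(a)\leq-r/(2\lambda)$ and $m(b)\geq r/(2\lambda)$.

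Choose $\eta>0$ with $\eta<1/(2\lambda)$ and $(\lambda+D)\eta<\delta$. Consider a path from $a$ to $b$ that avoids the open ball of radius $\delta r$. The function $m$ changes by at most $\lambda D$ along each edge. So there is a subpath on which $|m|\leq\eta r$, and whose endpoints have values of $m$ differing by at least $\eta r$. Every vertex $g$ of this subpath satisfies
\[
\delta r\leq |g|\leq\lambda\eta r+D\,d'(g,H),
\]
so $d'(g,H)\geq\eta r$. Hence $m$ changes by at most $\lambda D$ along any part of the subpath of length at most $\epsilon\eta r$. The length of the subpath is therefore at least $\big(\eta r/(\lambda D)-1\big)\lfloor\epsilon\eta r\rfloor$.

\emph{Upper bound.} Let $e_1,\dots,e_n$ be a basis of $F$. For $i\neq j$, let $\rho_{ij}$ and $\lambda_{ij}$ be the transvections $e_i\mapsto e_ie_j$ and $e_i\mapsto e_je_i$. They generate a subgroup $G_0$ of index two in $\Out(F)$. Call two of them \emph{linked} if they generate $\mathbb Z^2$ in $\Out(F)$. For all $j,k\neq i$, the elements $\rho_{ij}$ and $\lambda_{ik}$ are linked. For distinct $i,j,k$, so are $\rho_{ik}$ and $\rho_{jk}$. Since $n\geq3$, any two transvections are joined by a chain of links.

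By a \emph{line} we mean a left coset of the cyclic group generated by one transvection, and by a \emph{plane} a left coset of the group generated by a linked pair. Abelian subgroups of $\Out(F)$ are undistorted \cite{Wi}, so planes are uniformly bi-Lipschitz to $\mathbb Z^2$.

Let $|a|=|b|=r$. After moving these points a bounded distance, we may assume $a,b\in G_0$. Write $a^{-1}b$ as a word of length $O(r)$ in the transvections, and insert a chain of links at each vertex of the corresponding path from $a$ to $b$. This gives lines $\ell_1\ni a,\ \ell_2,\dots,\ell_N\ni b$ with $N=O(r)$. Each of them is at distance $O(r)$ from the identity, and consecutive ones lie in a common plane. Choose $g_i\in\ell_i$ with $r/2\leq|g_i|=O(r)$, taking $g_1=a$ and $g_N=b$.

Consider the plane containing $g_i$ and $g_{i+1}$. If it meets the ball of radius $\delta r$ about the identity, then the intersection lies in a square of side $O(\delta r)$ centered at one of its points. For $\delta$ small, independently of $r$, both $g_i$ and $g_{i+1}$ are outside this square. Going around the square if necessary, we join them by a path of length $O(r)$ in the grid $\mathbb Z^2$. Concatenating these paths gives a path of length $O(r^2)$ from $a$ to $b$. Once its steps are replaced by paths of bounded length in the Cayley graph, it still avoids the ball of radius $\delta r/2$.
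\end{proof}

\subsection{Conjugators}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Let $\psi=g^{-1}\phi g$. Fix a large constant $\tau_0=\tau_0(n)$, and put
\[
k=\lceil\tau_0/\tau(\phi)\rceil,\qquad \theta=\phi^k,\qquad t=\tau(\theta)\geq\tau_0.
\]
An isometry of a hyperbolic space with large translation length has an invariant quasi-geodesic axis with uniform constants. Let $\mathcal A\subset\FF$ be such an axis for $\theta$, and let $\alpha(z)$ be the distance from $\pi(z)$ to $\mathcal A$. Then $\dF(z,\theta^2z)\approx2\alpha(z)+2t$ for every $z\in K$.

Put $x=o$ and $y=\theta^jgo$. We choose $j$ so that the projections of $\pi(x)$ and $\pi(y)$ to $\mathcal A$ are at distance $\lesssim t$. Then $\dF(x,y)\lesssim\alpha(x)+\alpha(y)+t$. Setting $x'=\theta^2x$ and $y'=\theta^2y$, we get
\[
\dF(x,x')+\dF(y,y')-\dF(x,y)-\dF(x',y')\gtrsim 2t.
\]
If $\tau_0$ is large enough, Theorem \ref{thm:four} applies. Since $d(y,\phi y)=d(o,\psi o)$, it gives
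\[
d(o,\theta^{j+2}go)\leq 2k\,d(o,\phi o)+4k\,d(o,\psi o)+R.
\]
The element $\theta^{j+2}g$ conjugates $\phi$ to $\psi$. The orbit map $\Out(F)\to K$ is a quasi-isometry, so this element satisfies the required bound.
\end{proof}

\end{document}
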